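\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem*{Main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\ve}{\varepsilon}
\newcommand{\q}{\mathfrak q}
\newcommand{\p}{\mathfrak p}
\newcommand{\h}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\Fin}{\mathcal F^{\mathrm{inst}}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
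\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\tpi}{2\pi\sqrt{-1}}

\begin{document}
\title[Instanton counting with arbitrary matter]
{Instanton counting with arbitrary matter.\\
$4$-dimensional Lagrangian gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Nakajima-Yoshioka and Nekrasov-Okounkov to every asymptotically free or conformal $\mathcal N=2$ gauge theory with semisimple gauge group and no Witten anomaly, half-hypermultiplets included. We define the partition function by the residue formula which Nekrasov's function satisfies for $\SU(r)$. We prove that this formula has a unique normalized solution $Z$, that $\ve_1\ve_2\log Z$ is regular at $\ve_1=\ve_2=0$, and that the limit is the unique normalized solution of the Seiberg-Witten monodromy problem. We also show that the resulting abelian varieties vary algebraically over the $u$-plane.
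\end{abstract}

\maketitle

\section*{Introduction}

A Lagrangian $\mathcal N=2$ gauge theory in four dimensions is given by a semisimple group $G$ and a symplectic representation $M$. For $G=\SU(r)$ and $M=0$, Nekrasov's partition function $Z(\ve_1,\ve_2,a;\q)$ collects the equivariant volumes of the framed moduli spaces of sheaves on $\mathbb P^2$. Nekrasov \cite{Nek} conjectured that $\ve_1\ve_2\log Z$ has no pole at $\ve_1=\ve_2=0$, and that its value there is the instanton part of the Seiberg-Witten prepotential. This was proved by Nakajima-Yoshioka \cite{NY} and by Nekrasov-Okounkov \cite{NO}. Our purpose is to remove the restriction on $(G,M)$.

We first recall what is known. Fundamental and adjoint matter for $\SU(r)$ are covered by \cite{NO}, and the pure theory for any $G$ by Braverman-Etingof \cite{BE}. Limit shapes were used for classical groups in \cite{NS} and for unitary quivers in \cite{NP}. When $M=N\oplus N^*$ with $N$ small enough, the blowup equations of \cite{NY} have been used to compute $Z$ \cite{KS,Kim}. Other $M$ are said to contain half-hypermultiplets. Contour integrals were proposed for some of them \cite{HKS}. The blowup method breaks down for them; see \cite{Gu} for this difficulty in six dimensions.

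For a general pair $(G,M)$, both sides of the conjecture have to be constructed. The Euler class of the matter bundle has no evident extension to the Uhlenbeck space. Seiberg-Witten geometries have been found case by case, and not for all theories in the classification \cite{BT}.

We define each side by a property which is known for $\SU(r)$ and makes sense in general. The first is the \emph{residue formula} \eqref{eq:res}, which expresses the residues of $Z$ in $a$ through terms of lower instanton number. It goes back to Zamolodchikov \cite{Za}. It was established for $\SU(2)$ in \cite{Po,FL} and for $\SU(r)$ by Sysoeva-Bykov \cite{SB}. The second is the \emph{Seiberg-Witten monodromy} (Definition~\ref{def:SW}): near each root hyperplane, the two periods attached to the root are those of the rank one theory. This formalizes the requirement from which the curves were found in \cite{SW,AF,KLYT}. Each condition leaves a polynomial undetermined in every order of $\q$, which we fix by a normalization. Both are overdetermined when the rank is at least $2$.

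\begin{Main}
Let $G$ be a simply connected semisimple group of rank $l$ and $M$ a symplectic representation. Assume that the theory is asymptotically free or conformal and has no Witten anomaly, or more generally that condition \textup{(H)} of \S\ref{sec:matter} holds.

\textup{(1)} The residue formula has a unique normalized solution $Z$. Its coefficients are rational functions, polynomial in the masses $m$.

\textup{(2)} $\ve_1\ve_2\log Z$ is regular at $\ve_1=\ve_2=0$. Its value $\Fin$ there is the unique normalized series with the Seiberg-Witten monodromy along every root.

\textup{(3)} Let $\tau$ be the period matrix \eqref{eq:tau} attached to $\Fin$. There are series $u_1,\dots,u_l$, deforming the basic invariants of the Weyl group, such that
\[
 \varrho\left(\partial u/\partial a\right)\varphi(\tau)
 \quad\text{has entries in}\quad \C[u_1,\dots,u_l,m][[\q]]
\]
for every holomorphic Siegel modular form $\varphi$ of level one and of any weight $\varrho$. In the asymptotically free or conformal case these entries have bounded degree in $u$ and $m$.
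\end{Main}

For pure $\SU(r)$, the function $Z$ is Nekrasov's and $\Fin$ is the series studied in \cite{NY}. The theorem applies equally to $E_7$ with an odd number of half-hypermultiplets, to $\Sp(2)$ with the $16$-dimensional representation, and to all orthosymplectic and trifundamental quivers in \cite{BT}. Part (3) takes the place of an explicit Seiberg-Witten curve.

Let us say what is not proved. For general $(G,M)$ we do not realize $Z$ as an integral over the Uhlenbeck space, and we do not compare the family in (3) with the individual curves proposed in the literature. All series are formal in $\q$.

For (1) we reduce to codimension two, as is done for Coulomb branches in \cite{BFN}. There the residue formula turns into the congruences which describe the equivariant cohomology of a flag variety \cite{KK}; the same structure governs category $\mathcal O$ \cite{Fi}. Half-hypermultiplets cause a sign problem, similar to the one met in \cite{BDFRT,Te}. For (2) and (3) we reduce to codimension one, where the $\SU(2)$ case of \cite{NY} serves as a local model.

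Here is the plan. In \S\ref{sec:matter} we fix the signs. In \S\ref{sec:SW} we formulate the monodromy problem. Parts (1), (2) and (3) are proved in \S\ref{sec:count}, \S\ref{sec:limit} and \S\ref{sec:geom} respectively.

\section{Matter representations}\label{sec:matter}

Let $G$ have $n$ simple factors. Let $\h$ be a Cartan subalgebra, $\Delta$ the set of roots, $W$ the Weyl group, $Q$ the coroot lattice, and $\rho^\vee$ half the sum of the positive coroots. On each factor take the invariant form for which short coroots have square length $2$. We collect these forms into a $\C^n$-valued form $(\ ,\ )$ and put $d_\alpha=(\alpha^\vee,\alpha^\vee)/2$. Then $(\alpha^\vee,a)=\alpha(a)d_\alpha$. We use variables $\q=(\q_1,\dots,\q_n)$. The \emph{order} of $\q^k$ is the sum $|k|$ of the entries of $k$.

Write
\[
 M=M_0\oplus\bigoplus_f(N_f\oplus N_f^*),
\]
where the $N_f$ are irreducible and $M_0$ is a sum of distinct irreducible symplectic representations. We give $N_f$ a mass $m_f$. The \emph{weights of $M$} are the linear forms $\pm(\chi(a)+m_f)$ for the weights $\chi$ of $N_f$, together with the weights of $M_0$. They are counted with multiplicity, and are evaluated on $\h$ by putting $m=0$. By the usual criterion for an irreducible representation to be symplectic,
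\begin{equation}\label{eq:half}
 \nu(\rho^\vee)\in\tfrac12+\Z\qquad\text{for every weight $\nu$ of $M_0$.}
\end{equation}

Define a vector $b$ by
\[
 \sum_{\alpha\in\Delta}\alpha(\kappa)^2-\frac12\sum_{\nu\in M}\nu(\kappa)^2=b\cdot(\kappa,\kappa).
\]
The theory is \emph{asymptotically free or conformal} if all entries of $b$ are nonnegative. It has \emph{no Witten anomaly} if $\frac12\sum_\nu\nu(\alpha^\vee)^2$ is even for every root $\alpha$.

We call a root $\alpha$ \emph{special} if some multiple $c\alpha$ is a weight of $M_0$. Then $2c$ is odd by \eqref{eq:half}. Hence $\alpha/2$ is a weight of $M_0$, $\alpha(Q)=2\Z$, and $\alpha$ is a long root of a factor $\Sp(r)$ with $r\ge1$. We assume throughout:
\begin{itemize}
\item[(H)] Every weight of $M_0$ proportional to a root has even multiplicity.
\end{itemize}

\begin{Lemma}
\textup{(H)} holds if $b\ge0$ and there is no Witten anomaly.
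\end{Lemma}

\begin{proof}
Let $\alpha=2e_1$ be a special root of $\Sp(r)$. If $3e_1$ is a weight of $M_0$, so are $\pm2e_1\pm e_j$. Then
\[
 \sum\nu(\alpha^\vee)^2\ge16r+2>8r+8=2\sum_{\beta\in\Delta}\beta(\alpha^\vee)^2,
\]
contrary to $b\geq 0$. So $\pm\alpha/2$ are the only weights proportional to $\alpha$. The other weights with $\nu(\alpha^\vee)\ne0$ come in fours $\{\pm\nu,\pm s_\alpha\nu\}$. Therefore the multiplicity of $\alpha/2$ has the parity of $\frac12\sum\nu(\alpha^\vee)^2$.
\end{proof}

A \emph{polarization} is a multiset $N$ such that $N\sqcup(-N)$ is the multiset of weights of $M$. By (H) there is an $s_\alpha$-stable polarization for every $\alpha$. There need not be a $W$-stable one. Put
\[
 P_N(\kappa,\kappa')=\prod_{\nu\in N}\nu^{\nu(\kappa)\nu(\kappa')}\in\C(a,m)^\times
 \qquad(\kappa,\kappa'\in Q).
\]
Up to sign this does not depend on $N$. Two $s_\alpha$-stable polarizations differ by changing the signs of $s_\alpha$-orbits of weights not proportional to $\alpha$. If $c=\nu(\alpha^\vee)$, changing the sign of the orbit of $\nu$ multiplies $P_N(\alpha^\vee,\kappa)$ by $(-1)^{c^2\alpha(\kappa)}$.

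Let $\gamma,\delta$ be orthogonal roots. A \emph{quadruple} is a set of four weights $(\pm p\gamma\pm p'\delta)/2$ of $M_0$, where $p,p'$ are positive integers. It is \emph{odd} if $pp'$ is odd. Looking at the $\delta$-string through these weights, we see that
\begin{equation}\label{eq:string}
 \text{$\gamma$ is special if there is a quadruple with $p$ odd and $p'$ even.}
\end{equation}
The weights outside the quadruples have a polarization stable under both $s_\gamma$ and $s_\delta$. Adding $(\pm p\gamma+p'\delta)/2$ from each quadruple gives an $s_\gamma$-stable polarization $N$. Adding $(p\gamma\pm p'\delta)/2$ instead gives an $s_\delta$-stable polarization $N'$. We have
\begin{equation}\label{eq:odd}
 P_N(\gamma^\vee,\delta^\vee)/P_{N'}(\gamma^\vee,\delta^\vee)=(-1)^{\#\{\text{odd quadruples}\}}.
\end{equation}

\begin{Proposition}\label{prop:or}
There are a $W$-equivariant symmetric bimultiplicative form $P$ on $Q$, with values $\pm P_N$, and signs $\zeta_\alpha(N)$, for all roots $\alpha$ and all $s_\alpha$-stable $N$, with the following properties.

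\textup{(1)} $P(\alpha^\vee,\kappa)=\zeta_\alpha(N)^{\alpha(\kappa)}P_N(\alpha^\vee,\kappa)$.

\textup{(2)} $\zeta_{w\alpha}(wN)=\zeta_\alpha(N)$ for $w\in W$.

\textup{(3)} If $\alpha$ is special, then $\zeta_\alpha(N)=1$. Otherwise, changing the sign of the orbit of $\nu$ multiplies $\zeta_\alpha(N)$ by $(-1)^{\nu(\alpha^\vee)}$.

Moreover, any two orthogonal roots have an even number of odd quadruples.
\end{Proposition}

\begin{proof}
Choose an $s_\alpha$-stable $N_\alpha$ for each simple root $\alpha$. We look for signs $\zeta_\alpha$ such that
\begin{equation}\label{eq:sym}
 \zeta_\alpha^{\alpha(\beta^\vee)}P_{N_\alpha}(\alpha^\vee,\beta^\vee)
 =\zeta_\beta^{\beta(\alpha^\vee)}P_{N_\beta}(\alpha^\vee,\beta^\vee)
\end{equation}
for all simple $\alpha,\beta$. If $\alpha\perp\beta$, this says that the number of odd quadruples is even, by \eqref{eq:odd}. Their weight spaces form a symplectic representation of $\SL_2\times\SL_2$ whose irreducible constituents are orthogonal. So all multiplicities are even, as required. For adjacent roots, orient each component of the Dynkin diagram away from one long root. An edge from $\alpha$ to $\beta$ then has $\beta(\alpha^\vee)=-1$, so \eqref{eq:sym} can be solved successively for $\zeta_\beta$.

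Define $P$ by (1) for simple $\alpha$ and $N=N_\alpha$. It is symmetric by \eqref{eq:sym}. By (1), the $\pm1$-valued form $P/P_{N_\alpha}$ is $s_\alpha$-invariant. Hence $P$ is $W$-equivariant, and (1) holds for every $\alpha$ and $N$ with some sign. The last assertion now follows from (1) and \eqref{eq:odd}.

If $\alpha(Q)=\Z$, then (1) determines $\zeta_\alpha(N)$, and (2), (3) follow. If $\alpha(Q)=2\Z$, then (1) does not involve the sign. Suppose that such an $\alpha$ is not special. We choose one sign $\zeta_\alpha(N)$ for the $W$-orbit of $\alpha$ and extend by (3) and (2). This is consistent if the stabilizer of $\alpha$ preserves $\zeta_\alpha$. The stabilizer is generated by the $s_\beta$ with $\beta\perp\alpha$. Using the polarization constructed above for $(\alpha,\beta)$, we see that $s_\beta$ changes $\zeta_\alpha$ by $(-1)^{\sum p}$, where the sum is over the quadruples. This is $1$ by \eqref{eq:string} and the last assertion.
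\end{proof}

We fix such $P$ and $\zeta$. When $M_0=0$ we take $P=P_N$ and $\zeta_\alpha(N)=1$ for $N=\bigoplus N_f$.

\section{Seiberg-Witten prepotential}\label{sec:SW}

Let $\cO=\C[a,m][\alpha^{-1}:\alpha\in\Delta]^W$, graded by the degree in $(a,m)$. We fix a linear projection $\pol\colon\cO\to\C[a,m]^W$ which preserves degrees. A series $\Fin=\sum_{k\ne0}\q^k\cF_k$ with $\cF_k\in\cO$ is \emph{normalized} if $\pol\Fin=0$.

Let $L(z)=\frac12z^2\log z-\frac34z^2$. The full prepotential is
\[
 \cF=-\tfrac12(a,a)\cdot\log\q+\sum_{\beta\in\Delta}L(\beta)-\sum_{\nu\in N}L(\nu)+\Fin,
\]
corrected by a constant quadratic form so that the period matrix $\tau=-\partial_a^2\cF/\tpi$ satisfies
\begin{equation}\label{eq:tau}
 e^{\tpi\,\tau(\kappa,\kappa')}
 =\frac{\q^{(\kappa,\kappa')}P(\kappa,\kappa')}{\prod_{\beta\in\Delta}\beta^{\beta(\kappa)\beta(\kappa')}}
 \exp\left(-\partial_\kappa\partial_{\kappa'}\Fin\right).
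\end{equation}

Fix a root $\alpha$ and an $s_\alpha$-stable $N$. Write $a=\bar a+x\alpha^\vee$ with $\alpha(\bar a)=0$, and let $K=\C(\bar a,m)$. Let $\mathcal S$ be the list of those roots and elements of $N$ which are of the form $\chi=\bar\chi+c_\chi x$ with $0\ne\bar\chi\in K$ and $c_\chi>0$. Put $e_\chi=1$ for roots and $e_\chi=-1$ for weights. Define $\psi_\chi(z)\in z^3K[[z]]$ by $\psi_\chi''=\log(1+z/\bar\chi)$, and set
\[
 \p=\zeta_\alpha(N)\,\q^{d_\alpha}\prod_{\chi\in\mathcal S}\bar\chi^{-e_\chi c_\chi^2},
 \qquad
 g_0=\sum_{\chi\in\mathcal S}e_\chi\bigl(\psi_\chi(c_\chi x)+\psi_\chi(-c_\chi x)\bigr).
\]
By Proposition~\ref{prop:or}(1), $P/P_N$ is the product of $\zeta_\alpha(N)^{\alpha(\kappa)\alpha(\kappa')/2}$ and a constant form on $Q/\Z\alpha^\vee$. So Taylor expansion in $x$ gives, for a suitable branch,
\begin{equation}\label{eq:near}
 \cF=-x^2\log\p+L_\alpha(x)+g_0+\Fin+C.
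\end{equation}
Here $L_\alpha$ is the contribution of the roots and weights proportional to $\alpha$. The term $C$ is $-\frac12(\bar a,\bar a)\cdot\log\q$ plus a function of $(\bar a,m)$.

We now attach a rank one prepotential $\cF_\alpha(x;\Lambda^4)$ to $\alpha$. If $\alpha$ is not special, it is the instanton part of the prepotential of the curve
\begin{equation}\label{eq:curve}
 \Lambda^2(w+w^{-1})=z^2+u,
\end{equation}
in the conventions of \cite[\S1]{NY}. If $\alpha$ is special, the weights proportional to $\alpha$ are those of $N^0\oplus N^0$ for a representation $N^0$ of $\SL_2$. The theory $(\SU(2),N^0\oplus N^0)$ has no special roots. We prove the Main Theorem for such theories first, and let $\cF_\alpha$ be the resulting series at $m=0$. In both cases put
\[
 \cG(x,s)=-x^2s+L_\alpha(x)+\cF_\alpha(x;e^s).
\]
For the curve \eqref{eq:curve} with $\Lambda^4=e^s$, we have $u=-\cG_s$, and the two periods of the Seiberg-Witten differential are $x$ and $-\cG_x$.

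\begin{Definition}\label{def:SW}
$\Fin$ has the \emph{Seiberg-Witten monodromy along $\alpha$} if there is $V\in K[[u,\q]]$ without constant term such that
\begin{equation}\label{eq:us}
 \partial_x\cF=\cG_x(x,s),\qquad\text{where}\quad s=\log\p-V(u,\q),\quad u=-\cG_s(x,s).
\end{equation}
\end{Definition}

Thus $x$ and $-\partial_x\cF$ are the periods of the rank one theory, with a scale $\Lambda^4$ which is a regular function of $u$ and $\q$. The last two equations of \eqref{eq:us} determine $u=x^2+O(\q)$ in $K((x))[[\q]]$. The first one is an identity in this ring:
\begin{equation}\label{eq:mono}
 \partial_x(g_0+\Fin)=2xV(u,\q)+(\partial_x\cF_\alpha)(x;e^s).
\end{equation}

\begin{Lemma}\label{lem:uniq}
At most one normalized series has the Seiberg-Witten monodromy along every root.
\end{Lemma}

\begin{proof}
The order $0$ part of $V$ is determined by $g_0$. Suppose that two such series, and their $V$'s, agree in orders $<D$. Then their $u$ and $e^s$ agree in orders $\le D$. For $|k|=D$, \eqref{eq:mono} gives $\partial_x(\cF_k-\cF_k')=2x(V_k-V_k')(x^2)$. So $\cF_k-\cF'_k$ has no pole along any root, and is a polynomial. It vanishes by the normalization, and then $V_k=V'_k$.
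\end{proof}

\section{Instanton counting}\label{sec:count}

Let $\KK$ be the localization of $\C[\ve_1,\ve_2]$ at all nonzero forms $i\ve_1+j\ve_2$ with $i,j\in\Z$. Put $\ve_+=(\ve_1+\ve_2)/2$ and $\hbar=\ve_1\ve_2$. For a root $\alpha$ and $i,j\ge1$ we write
\begin{gather*}
 h_{\alpha,i,j}=i\ve_1+j\ve_2-\alpha(a),\qquad a'=a-j\ve_2\alpha^\vee,\\
 [z]_{i,j}=\prod_{0\le i_0<i,\ 0\le j_0<j}(z-i_0\ve_1-j_0\ve_2).
\end{gather*}
On the hyperplane $h_{\alpha,i,j}=0$ we define
\[
 R_{\alpha,i,j}=\zeta_\alpha(N)^{ij}\,
 \frac{\prod_{\nu\in N,\ c=\nu(\alpha^\vee)>0}\,[\nu-\ve_+]_{ci,cj}}
 {\prod'_{\beta\in\Delta,\ c=\beta(\alpha^\vee)>0}\,[\beta]_{ci,cj}}.
\]
Here $N$ is $s_\alpha$-stable, and the prime means that the vanishing factor of $[\alpha]_{2i,2j}$ is omitted. The weight $\alpha/2$ shows that
\begin{equation}\label{eq:zero}
 R_{\alpha,i,j}=0\qquad\text{if $\alpha$ is special and $ij$ is odd.}
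\end{equation}
Changing the sign of the orbit of $\nu$ multiplies $[\nu-\ve_+]_{ci,cj}$ by $(-1)^{c^2ij}$. By Proposition~\ref{prop:or} and \eqref{eq:zero}, $R$ is therefore independent of $N$ and $W$-equivariant.

\begin{Definition}
A \emph{solution} is a series $Y=\sum_{k\ge0}\q^kY_k$ with the following properties. Each $Y_k$ is a $W$-invariant element of $\KK[a,m][h_{\alpha,i,j}^{-1}]$ with at most simple poles on the hyperplanes $h_{\alpha,i,j}=0$. On each of these hyperplanes the \emph{residue formula} holds:
\begin{equation}\label{eq:res}
 h_{\alpha,i,j}\,Y_k(a)=R_{\alpha,i,j}\,Y_{k-ijd_\alpha}(a').
\end{equation}
A solution $Z$ is \emph{normalized} if $Z_0=1$ and $\pol\log Z=0$.
\end{Definition}

To apply $\pol$ we expand in powers of $\ve/\alpha(a)$. Only finitely many terms have nonnegative degree in $(a,m)$.

Sysoeva-Bykov \cite[(3.2)]{SB} proved that Nekrasov's partition function for $\SU(r)$ with $N_F$ fundamental hypermultiplets is a solution. Their masses are our $\ve_+-m_f$. For $N_F\le2r-3$, every fixed point with $k>0$ contributes a term of negative degree in $(a,m)$, so this solution is normalized. Our proofs use only the case $r=2$, $N_F=0$.

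\begin{Remark}
The following picture motivates \eqref{eq:res}, and is not used below. The subtorus $h_{\alpha,i,j}=0$ fixes a one-parameter family of genuine instantons of charge $ij$ in the subgroup $\SU(2)_\alpha$. It acts on their fiber over the origin through $a'$. The ratio $R$ is the localization weight of this family, and $Y(a')$ accounts for further point-like instantons at the origin. So \eqref{eq:res} is what one expects of any integral which is compatible with bubbling.
\end{Remark}

\begin{Theorem}\label{thm:ext}
A solution defined in orders $<D$ extends to order $D$. Each new coefficient is unique up to an element of $\KK[a,m]^W$.
\end{Theorem}

We need the following property of a Weyl group $W_*$. Call a family $(F_w)$ of holomorphic germs at the origin \emph{compatible} if $F_w=F_{s_\gamma w}$ on the hyperplane $\gamma=0$ whenever both are defined. The germs may depend on parameters.

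\begin{Lemma}\label{lem:GKM}
A compatible family indexed by a lower set for the Bruhat order extends to a compatible family indexed by $W_*$.
\end{Lemma}

\begin{proof}
By \cite{KK}, for each $v$ there is a compatible family of polynomials which vanishes unless $w\ge v$, and whose value at $v$ is the product of the positive roots $\gamma$ with $s_\gamma v<v$. If $F_w=0$ for all $w<v$, then $F_v$ is divisible by this product. By induction on the length, the given family is the restriction of a linear combination of these families.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Uniqueness is clear. Fix $k$ with $|k|=D$.

\emph{Step 1: reduction to codimension two.}
Let $\Pi$ be the product of the $h_{\alpha,i,j}$ with $ij\le D$ and $R_{\alpha,i,j}\ne0$. Let $X\subset\operatorname{Spec}\KK[a,m]$ be the reduced hypersurface $\Pi=0$. The residue formula prescribes the restriction of $\Pi Y_k$ to each component of $X$. It is enough to show that this rational function on $X$ is regular. We can then lift it to $\KK[a,m]$, divide by $\Pi$, and average over $W$.

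Since $X$ is Cohen-Macaulay, regularity can be checked in codimension one. The only loci in question are given by two equations
\[
 \alpha(a)=i\ve_1+j\ve_2,\qquad\beta(a)=i'\ve_1+j'\ve_2,
\]
with $\beta\ne\pm\alpha$ and integer coefficients. By faithful flatness, it suffices to prove holomorphy at one complex point of such a locus.

Write this point as $a=a_0+\ve_1\lambda+\ve_2\mu$. Here $\alpha(a_0)=\beta(a_0)=0$, and $\lambda,\mu$ are rational combinations of $\alpha^\vee,\beta^\vee$. We take $\ve_1,\ve_2>0$ with irrational ratio, and $(a_0,m)$ very general. Let $\Delta'$ be the set of roots in the span of $\alpha,\beta$. Let $\Delta_*\subset\Delta'$ consist of the roots which are integral on $\lambda$ and $\mu$. It is a root system of rank $2$; let $W_*$ be its Weyl group. For $w\in W_*$ put
\[
 a_w=a_0+\ve_1\lambda+\ve_2w\mu+\xi,\qquad k_w=k+(\lambda,w\mu-\mu).
\]
We let $\xi\in\h$ vary near $0$, and $(m,\ve)$ near the chosen values. For $\gamma\in\Delta_*$ with $i=\gamma(\lambda)>0$ and $j=\gamma(w\mu)>0$, we have
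\[
 h_{\gamma,i,j}(a_w)=-\gamma(\xi),\qquad a_w'=a_{s_\gamma w},\qquad k_w-ijd_\gamma=k_{s_\gamma w}.
\]

\emph{Step 2: the perturbative factor.}
Let $\Gamma(z)=1/\Gamma_2(z+\ve_1+\ve_2|\ve_1,\ve_2)$, where $\Gamma_2$ is the Barnes double gamma function. It is entire, has simple zeros exactly at $-i\ve_1-j\ve_2$ with $i,j\ge1$, and satisfies
\begin{equation}\label{eq:Barnes}
 \frac{\Gamma(z)\,\Gamma(z-i\ve_1-j\ve_2)}{\Gamma(z-i\ve_1)\,\Gamma(z-j\ve_2)}=[z]_{i,j}.
\end{equation}
Put $\Gamma_\Delta=\prod_{\beta\in\Delta}\Gamma(\beta)$ and $\Gamma_N=\prod_{\nu\in N}\Gamma(\nu-\ve_+)$.

Apply \eqref{eq:Barnes} to each pair $\{\chi,s_\gamma\chi\}$. On $h=h_{\gamma,i,j}=0$, the numerator of $R_{\gamma,i,j}$ becomes $\Gamma_N(a)/\Gamma_N(a')$, and the denominator becomes the limit of $h^{-1}\Gamma_\Delta(a)/\Gamma_\Delta(a')$. For the pair $\pm\gamma$ one uses that the only vanishing factor is $\Gamma(h-i\ve_1-j\ve_2)$. So, as in \cite{BBRT,SB}, the residue formula reads
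\begin{equation}\label{eq:edge}
 (\Gamma_\Delta Y_{k_w})(a_w)=\theta(w,s_\gamma w)\,(\Gamma_\Delta Y_{k_{s_\gamma w}})(a_{s_\gamma w})
 \qquad\text{on }\gamma(\xi)=0,
\end{equation}
where, for any $s_\gamma$-stable $N$,
\[
 \theta(w,s_\gamma w)=\zeta_\gamma(N)^{\gamma(\lambda)\gamma(w\mu)}\,\Gamma_N(a_w)/\Gamma_N(a_{s_\gamma w}).
\]

Call a weight \emph{resonant} if it lies in the span of $\Delta'$ and takes values in $\frac12+\Z$ on both $\lambda$ and $\mu$. It is then a weight of $M_0$. Only resonant weights can produce zeros of $\Gamma_N$ near the points $a_w$.

\emph{Step 3: there is no resonant weight.}
All $\Gamma_N(a_w)$ are units. Equation \eqref{eq:edge} is unchanged if we swap $w$ and $s_\gamma w$. If $\gamma(\lambda)\gamma(w\mu)=0$, it holds by $W$-invariance, with $\theta=1$. So it holds whenever $w$ and $s_\gamma w$ lie in $U=\{w:|k_w|<D\}$.

Consider the graph on $W_*$ with edges $(w,s_\gamma w)$. We claim that at $\xi=0$ the product of the $\theta$'s around any cycle is $1$. The group $W_*$ is presented by its reflections with the relations $s_\gamma^2=1$ and $s_\gamma s_\delta s_\gamma=s_{s_\gamma\delta}$ \cite[Theorem~2.4.3]{Ca}. So it suffices to treat the cycles
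\[
 w,\quad tw,\quad stw,\quad sw\qquad(s=s_\gamma,\ t=s_\delta).
\]
Replacing $\mu$ by $w\mu$, we may assume $w=1$. Use an $s$-stable $N$ on the second and fourth edges, a $t$-stable $N'$ on the first, and $sN'$ on the third. Write $\Gamma_N(\lambda,\mu)$ for the value at $a_0+\ve_1\lambda+\ve_2\mu$, and put
\[
 B_N=\frac{\Gamma_N(\lambda,\mu)\,\Gamma_N(s\lambda,t\mu)}{\Gamma_N(s\lambda,\mu)\,\Gamma_N(\lambda,t\mu)}.
\]
We have $\Gamma_{sN'}(\lambda,s\mu)=\Gamma_{N'}(s\lambda,\mu)$, and likewise for $N$ and for $t\mu$. Hence the product around the cycle is
\begin{equation}\label{eq:hol}
 \left(\zeta_\gamma(N)^{\gamma(\delta^\vee)}\zeta_\delta(N')^{\delta(\gamma^\vee)}\right)^{\gamma(\lambda)\delta(\mu)}B_{N'}/B_N.
\end{equation}
By \eqref{eq:Barnes}, a weight $\nu$ contributes to $B_N$ a product of linear factors, or the inverse of such a product. The factors are the centers of the cells of a rectangle with sides $|\gamma(\lambda)\nu(\gamma^\vee)|$ and $|\delta(\mu)\nu(\delta^\vee)|$. Each of them changes sign when $\nu$ does. Therefore
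\[
 B_{N'}/B_N=\left(P_{N'}(\gamma^\vee,\delta^\vee)/P_N(\gamma^\vee,\delta^\vee)\right)^{\gamma(\lambda)\delta(\mu)}.
\]
By Proposition~\ref{prop:or}(1) and the symmetry of $P$, \eqref{eq:hol} equals $1$. This proves the claim.

Choose a square root $g_w$ of the unit $(\Gamma_N\Gamma_{-N})(a_w)$, which does not depend on $N$. On $\gamma(\xi)=0$ we have $\theta(w,s_\gamma w)^2=\pm g_w^2/g_{s_\gamma w}^2$. So $\theta(w,s_\gamma w)$ is a constant multiple of $g_w/g_{s_\gamma w}$. By the claim, we can rescale the $g_w$ so that all these constants are $1$. Then the holomorphic germs
\[
 F_w=(\Gamma_\Delta Y_{k_w})(a_w)/g_w\qquad(w\in U)
\]
form a compatible family.

Choose positive roots of $\Delta_*$ so that $\lambda$ is dominant, and write $\mu=w_1\mu_-$ with $\mu_-$ antidominant. Then $|k_w|$ is a nondecreasing function of $ww_1$ for the Bruhat order, so $Uw_1$ is a lower set. Lemma~\ref{lem:GKM} gives a germ $F_1$. The germ $g_1F_1/\Gamma_\Delta$ has at most simple poles, with exactly the prescribed residues. Its product with $\Pi$ is the required holomorphic extension.

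\emph{Step 4: there is a resonant weight.}
By \eqref{eq:half}, this weight has even order modulo the root lattice of $\Delta'$. So $\Delta'$ is of type $A_1\times A_1$ or $C_2$. Hence either $\Delta_*=\{\pm\gamma,\pm\delta\}$ with $\gamma\perp\delta$, or $\Delta_*$ is of type $C_2$.

In the second case let $\pm\gamma,\pm\delta$ be the short roots. The halves $\eta=(\pm\gamma\pm\delta)/2$ of the long roots are the minuscule weights in the class of the resonant weight. So they are weights of $M_0$, of multiplicity at least $2$ by (H), and they are resonant. By \eqref{eq:zero}, long roots give neither components of $X$ nor poles of the given coefficients near the points $a_w$. We put one copy of the four weights $\eta$ into all our polarizations, and move their factors out of $\Gamma_N$, dividing $\Gamma_\Delta$ by them instead. This does not affect \eqref{eq:edge}, and $\Gamma(2\eta)/\Gamma(\eta-\ve_+)$ is a unit near each $a_w$.

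In both cases $\Gamma_\Delta$ is now a unit times $\Gamma(\gamma)\Gamma(-\gamma)\Gamma(\delta)\Gamma(-\delta)$. So the coefficient $R$ for $\gamma$ or $\delta$ is the product of a function of $\ve$, the ratio of the values of this unit at $a'$ and $a$, and a polynomial $\theta$. In particular it is holomorphic.

If at most one component of $X$ passes through our point, nothing remains to be proved. Otherwise there are two, say $h_{\gamma,i,j}=0$ and $h_{\delta,i',j'}=0$, and they cross normally. We must show that the two iterated residues agree. With $s=s_\gamma$ and $t=s_\delta$, this follows from
\begin{equation}\label{eq:square}
 \theta(1,s)\,\theta(s,st)=\theta(1,t)\,\theta(t,st)\qquad\text{at }\xi=0.
\end{equation}
It suffices to check this polynomial identity at points chosen as in Step~1, since they are Zariski dense in the intersection.

Use all the weights instead of a polarization. Then both sides are replaced by their squares up to sign, and they consist of the same linear factors. So the two sides of \eqref{eq:square} vanish together. Suppose that they do not vanish. We repeat the computation of \eqref{eq:hol}, replacing each value of $\Gamma$ by its leading Taylor coefficient. We take $N,N'$ as in \eqref{eq:odd} on the weights which have not been moved. The only change is that a linear factor equal to $0$ is omitted, and contributes no sign. So the ratio of the two sides is $(-1)^z$, where $z$ counts the quadruples for which the rectangle of $(-p\gamma+p'\delta)/2$ contains a factor $0$. These are the resonant quadruples with
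\[
 i'/i<p/p'<j'/j.
\]

For a resonant quadruple, $pi+p'i'$ and $pj+p'j'$ are odd, so $p/p'$ differs from $i'/i$ and $j'/j$. If it exceeds both, then $\theta(1,s)=0$. If it is less than both, then $\theta(1,t)=0$. So it lies between them, and $z$ is either $0$ or the number of all resonant quadruples.

In a resonant quadruple, $p$ and $p'$ are not both even. If $p$ were odd and $p'$ even, then $ij$ would be odd, and $R_{\gamma,i,j}=0$ by \eqref{eq:string} and \eqref{eq:zero}. The opposite case is excluded in the same way. So resonant quadruples are odd. If one odd quadruple is resonant, all are. Their number is even by Proposition~\ref{prop:or}, and in type $C_2$ we have set aside exactly two of them. Thus $z$ is even, and \eqref{eq:square} holds.
\end{proof}

\begin{Corollary}
There is a unique normalized solution $Z$. The coefficient $Z_k$ is homogeneous of degree $-b\cdot k$ in $(a,m,\ve)$.
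\end{Corollary}

\begin{proof}
Adding a polynomial to $Z_k$ adds the same polynomial to the coefficient of $\q^k$ in $\log Z$. This gives existence and uniqueness. Homogeneity follows from uniqueness, since $R_{\alpha,i,j}/h_{\alpha,i,j}$ has degree $-ij\,b\cdot d_\alpha$.
\end{proof}

This is part (1) of the Main Theorem.

\section{Behavior at $\ve_1,\ve_2=0$}\label{sec:limit}

Fix a root $\alpha$ and use the notation of \S\ref{sec:SW}. Let $\cA$ be the ring of formal sums $\sum_{d\ge d_0}f_d$, where $f_d$ is homogeneous of degree $d$ in $(x,\ve_1,\ve_2)$ and
\[
 f_d\in K\otimes\KK[x]\left[(i\ve_1+j\ve_2\pm2x)^{-1}:i,j\ge1\right].
\]
Let $\cA^0$ be the subring where all $f_d$ are polynomial in $x$. Let $\cA^\reg$ be the subring where $\KK$ is replaced by $\C[\ve_1,\ve_2]$. We call its elements, and series with coefficients in it, \emph{regular}. We have $\cA^0\cap\cA^\reg=K[[x,\ve_1,\ve_2]]$. Setting $\ve_1=\ve_2=0$ maps $\cA^\reg$ to $K((x))$; we call this the \emph{limit}.

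Let $R^0_{i,j}$ be the part of the fraction in $R_{\alpha,i,j}$ which comes from multiples of $\alpha$. A \emph{local solution} is a series $Y\in\cA[[\q]]$ which is even in $x$, has at most simple poles, and satisfies
\[
 (i\ve_1+j\ve_2-2x)Y\big|_{2x=i\ve_1+j\ve_2}=\p^{ij}R^0_{i,j}\,Y\big|_{2x=i\ve_1-j\ve_2}\qquad(i,j\ge1).
\]
The coefficients of lowest order of a local solution lie in $\cA^0$.

\begin{Lemma}\label{lem:gauge}
There is $g\in K[[x^2,\ve_1,\ve_2]]$, with terms of degree $\ge3$ and with limit $g_0$, such that $e^{g/\hbar}Y$ is a local solution for every solution $Y$.
\end{Lemma}

\begin{proof}
For $\chi\in\mathcal S$ put
\[
 \tilde\psi_\chi=\frac{\ve_1\partial/2}{\sinh(\ve_1\partial/2)}\,\frac{\ve_2\partial/2}{\sinh(\ve_2\partial/2)}\,\psi_\chi.
\]
Its central second difference with steps $\ve_1,\ve_2$ is $\hbar\log(1+z/\bar\chi)$. Define $g$ in the same way as $g_0$, using $\tilde\psi_\chi(z)$ for weights and $\tilde\psi_\chi(z+\ve_+)$ for roots. Summing the second differences over the rectangles, we get
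\[
 \q^{ijd_\alpha}R_{\alpha,i,j}=\p^{ij}R^0_{i,j}\exp\bigl((g(a')-g(a))/\hbar\bigr).\qedhere
\]
\end{proof}

Let $Z_\alpha(x;\p)$ be the normalized solution of the rank one theory attached to $\alpha$ in \S\ref{sec:SW}, at $m=0$. It is a local solution, and $\hbar\log Z_\alpha$ is regular with limit $\cF_\alpha$. If $\alpha$ is not special, this is the theorem of \cite{NY} for $\SU(2)$, together with \cite{SB}. If $\alpha$ is special, it is Theorem~\ref{thm:limit} below for a theory without special roots.

For the moment regard $\p$ as an independent variable, and put $\hat u=x^2-\hbar\,\p\partial_\p$. The function $x^2-\hbar d$ has the same value at $(2x,d)=(i\ve_1+j\ve_2,d)$ and at $(i\ve_1-j\ve_2,d-ij)$. Hence functions of $\hat u$ preserve the equations of a local solution. For $\cW\in K[[u,\ve_1,\ve_2,\q]]$ with $\cW(x^2)|_{\q=0}=g$, we thus get a local solution
\[
 Z_\cW=\exp\bigl(\cW(\hat u)/\hbar\bigr)Z_\alpha.
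\]
The value of $\p$ is always substituted after $\hat u$ has acted. The Hamilton-Jacobi equation in the next proof is familiar from \cite{LNS}.

\begin{Lemma}\label{lem:WKB}
Let $\cW_0$ be the limit of $\cW$. Define $u,s$ as in \eqref{eq:us} with $V=\partial_u\cW_0$.

\textup{(1)} $\hbar\log Z_\cW$ is regular, with limit
\begin{equation}\label{eq:crit}
 \cF_\alpha(x;e^s)+\cW_0(u)-(x^2-u)(s-\log\p).
\end{equation}
This expression is stationary in $u$ and $s$.

\textup{(2)} For $\Psi\in K[[u,\ve_1,\ve_2]]$, the series $\Psi(\hat u)Z_\cW/Z_\cW$ is regular, with limit $\Psi(u,0,0)$.
\end{Lemma}

\begin{proof}
Put $F_t=\hbar\log\left(\exp(t\cW(\hat u)/\hbar)Z_\alpha\right)$. Since $g/\hbar$ has positive degree, each homogeneous component of each coefficient of $F_t$ is a polynomial in $t$. We have
\[
 \partial_tF_t=\cW\left(x^2-(\p\partial_\p F_t)-\hbar\,\p\partial_\p\right)\cdot1.
\]
As $F_0$ is regular, so is every Taylor coefficient of $F_t$ in $t$, by induction. The limit of $F_t$ is the unique formal solution of $\partial_tF=\cW_0(x^2-\p\partial_\p F)$ with initial value $\cF_\alpha$.

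Replace $\cW_0$ by $t\cW_0$ in \eqref{eq:crit} and in the definition of $u,s$. The equations for $u,s$ say exactly that the expression is stationary. So its derivatives by $t$ and $\log\p$ are $\cW_0(u)$ and $x^2-u$. Hence it is this solution, which proves (1). The series in (2) equals $\Psi(x^2-(\p\partial_\p F_1)-\hbar\,\p\partial_\p)\cdot1$, so (2) follows.
\end{proof}

\begin{Lemma}\label{lem:local}
\textup{(1)} Let $Y$ be a local solution with $Y_0=e^{g/\hbar}$. If $\hbar\log Y$ is regular in orders $<D$, its coefficients of order $D$ lie in $\cA^0+\cA^\reg$. If it is regular, then $Y=Z_\cW$ for some $\cW$.

\textup{(2)} Let $Y$ be any local solution. If $Y/Z_\cW$ is regular in orders $<D$, its coefficients of order $D$ lie in $\cA^0+\cA^\reg$. If it is regular, its limit lies in $K[[u,\q]]$.
\end{Lemma}

\begin{proof}
(1) Suppose inductively that $Y=Z_\cW$ in orders $<D$. Since $Y-Z_\cW$ is a local solution, the coefficients $w_k$ of $\hbar\log Y-\hbar\log Z_\cW$ with $|k|=D$ lie in $\cA^0$. With Lemma~\ref{lem:WKB}(1) this gives the first assertion. If the $w_k$ are regular, they lie in $K[[x^2,\ve_1,\ve_2]]$. Adding $\sum\q^kw_k|_{x^2=u}$ to $\cW$, we get $Y=Z_\cW$ in orders $\le D$.

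(2) Argue in the same way, subtracting local solutions $\q^k\Psi_k(\hat u)Z_\cW$ from $Y$ and using Lemma~\ref{lem:WKB}(2).
\end{proof}

We now prove part (2) of the Main Theorem.

\begin{Theorem}\label{thm:limit}
The coefficients $F_k$ of $\ve_1\ve_2\log Z$ lie in $\C[a,m,\ve_1,\ve_2][h_{\alpha,i,j}^{-1}]$. The limit $\Fin$ is the unique normalized series with the Seiberg-Witten monodromy along every root.
\end{Theorem}

\begin{proof}
Assume the first assertion in orders $<D$, and let $|k|=D$. Let $\vartheta$ be a linear form on $\KK$ which is supported in one degree and vanishes on $\C[\ve_1,\ve_2]$. Applying it to the expansion of $F_k$ in powers of $\ve/\alpha(a)$, we get $\vartheta(F_k)\in\cO$.

For each root, Lemmas~\ref{lem:gauge} and \ref{lem:local}(1) give $F_k\in\cA^0+\cA^\reg$. Now $\vartheta$ kills $\cA^\reg$ and maps $\cA^0$ to $K[[x]]$. So $\vartheta(F_k)$ has no pole along any root, and is a polynomial. It is zero because $\pol F_k=0$. As $\vartheta$ is arbitrary, no form $i\ve_1+j\ve_2$ occurs in the denominator of $F_k$. This proves the first assertion.

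By Lemma~\ref{lem:local}(1), we have $e^{g/\hbar}Z=Z_\cW$ for some $\cW$. So $g_0+\Fin$ equals \eqref{eq:crit}. Differentiating by $x$ and using stationarity, we get \eqref{eq:mono} with $V=\partial_u\cW_0$. Uniqueness is Lemma~\ref{lem:uniq}.
\end{proof}

\begin{Remark}
By regularity and homogeneity, $F_k$ has degree at most $2-b\cdot k$ in $(a,m)$. If all entries of $b$ are at least $3$, the choice of $\pol$ is therefore irrelevant. In that case $Z$ is the only solution with $Z_0=1$ whose other coefficients have negative degree in $(a,m)$. For $b\ge0$, the choice matters only in degrees $\le2$.
\end{Remark}

\section{Seiberg-Witten geometry}\label{sec:geom}

For each root $\alpha$ we now have a series $\cW$ with $e^{g/\hbar}Z=Z_\cW$, and hence a local coordinate $u$. Let $\mathcal R$ be the ring of series in $\cO[[\q]]$ which lie in $K[[u,\q]]$ for every $\alpha$. It is the ring of functions on the $u$-plane. We give $\q^k$ the degree $b\cdot k$.

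\begin{Proposition}\label{prop:u}
Let $f_1,\dots,f_l$ be homogeneous generators of $\C[a]^W$. There are homogeneous $u_i=f_i+O(\q)$ in $\mathcal R$, and $\mathcal R=\C[u_1,\dots,u_l,m][[\q]]$.
\end{Proposition}

\begin{proof}
By Theorem~\ref{thm:ext} there is a unique solution $Y$ with $\pol(Y/Z)=f_i$. The proof of Theorem~\ref{thm:limit}, with Lemma~\ref{lem:local}(2), shows that $Y/Z$ is regular and that its limit $u_i$ lies in $\mathcal R$. The coefficients of lowest order of any element of $\mathcal R$ have no poles, so they are polynomials in $f_i$ and $m$. The last assertion follows by successive subtraction.
\end{proof}

Let $\varrho$ be a rational representation of $\operatorname{GL}(\h)$. Let $\varphi$ be a holomorphic Siegel modular form of weight $\varrho$ for $\Sp(Q\oplus Q^*)$, so that
\[
 \varphi\left((A\tau+B)(C\tau+D)^{-1}\right)=\varrho(C\tau+D)\varphi(\tau),
 \qquad
 \varphi(\tau)=\sum_{T\ge0}c(T)e^{\tpi\langle T,\tau\rangle}.
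\]
Here $T$ runs over the positive semidefinite elements of $\operatorname{Sym}^2Q$. We substitute \eqref{eq:tau} into the Fourier series. Finitely many $T$ contribute to each order in $\q$, and each weight $\nu$ appears with the exponent $T(\nu)\ge0$. So $\varphi(\tau)$ is a series in $\q$ with poles only along the roots. It is homogeneous of degree $0$.

\begin{Lemma}\label{lem:mod}
For every root, $\varrho\bigl(\partial(u,\bar a)/\partial(x,\bar a)\bigr)\varphi(\tau)$ has entries in $K[[u,\q]]$.
\end{Lemma}

\begin{proof}
First suppose that $\alpha$ is not special. Put
\[
 \sigma=-\frac{\cG_{xx}}{\tpi},\qquad\omega=-\cG_{xs},\qquad E=-\tpi\,\frac{\cG_{ss}}{\omega^2}.
\]
Let $\theta_{00},\theta_{10},\theta_{01}$ be the Jacobi theta constants at $\sigma$. For the curve \eqref{eq:curve} we have
\begin{equation}\label{eq:theta}
 \omega^2(\theta_{00}^4+\theta_{10}^4)=4u,\qquad
 \omega^2\theta_{00}^2\theta_{10}^2=-4\Lambda^2,\qquad
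 E=-2\,\partial_\sigma\log\theta_{01}.
\end{equation}
The first two formulas are classical; see \cite[\S4]{GNY}. The third is the contact term equation \cite[\S1]{NY}. Let $\Gamma^0(4)\subset\SL_2(\Z)$ consist of the matrices whose upper right entry is divisible by $4$. Its ring of modular forms is $\C[\theta_{00}^4+\theta_{10}^4,\theta_{00}^2\theta_{10}^2]$. Hence $\omega^w$ times a modular form of weight $w$ is a homogeneous polynomial of degree $w/2$ in $u$ and $\Lambda^2$.

By \eqref{eq:near} and \eqref{eq:crit},
\[
 \cF=\cG(x,s)+su+S(\bar a,u),\qquad S=\cW_0-u\log\p+C,
\]
and the right hand side is stationary in $s$ and $u$. Put $y=-\omega^2S_{uu}/\tpi$ and $\xi=-\omega S_{u\bar a}/\tpi$. Note that $S_{uu}$ and $S_{u\bar a}$ lie in $K[[u,\q]]$. Differentiating $u=-\cG_s$, $s=-S_u$, $\cF_x=\cG_x$ and $\cF_{\bar a}=S_{\bar a}$, we get
\begin{gather*}
 \tau_{xx}=\sigma+\frac y{1-Ey},\qquad
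 \tau_{x\bar a}=\frac\xi{1-Ey},\qquad
 \tau_{\bar a\bar a}=-\frac{S_{\bar a\bar a}}{\tpi}+\frac{E\,\xi\otimes\xi}{1-Ey},\\
 \frac{\partial(u,\bar a)}{\partial(x,\bar a)}=\begin{pmatrix}\omega&0\\0&1\end{pmatrix}J,
 \qquad
 J=\begin{pmatrix}(1-Ey)^{-1}&E\xi(1-Ey)^{-1}\\0&1\end{pmatrix}.
\end{gather*}

Group the Fourier series of $\varphi$ by the image $T_0$ of $T$ in $\operatorname{Sym}^2(Q/\Z\alpha^\vee)$:
\[
 \varphi=\sum_{T_0}\varphi_{T_0}(\tau_{xx},\tau_{x\bar a})\,e^{\tpi\langle T_0,\tau_{\bar a\bar a}\rangle}.
\]
Let $\SL_2$ act on the symplectic plane spanned by $\alpha^\vee$ and $\alpha/2$, and trivially on its orthogonal complement. Then $\Gamma^0(4)$ preserves $Q\oplus Q^*$, because it changes any element of this lattice by an element of $\Z\alpha^\vee\oplus\Z\alpha$. An element $\gamma$ with lower row $(c,d)$ sends $(\tau_{xx},\tau_{x\bar a},\tau_{\bar a\bar a})$ to
\[
 \left(\gamma\tau_{xx},\ \tau_{x\bar a}/j_*,\ \tau_{\bar a\bar a}-c\,\tau_{x\bar a}\otimes\tau_{x\bar a}/j_*\right),
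 \qquad j_*=c\tau_{xx}+d.
\]
The automorphy factor is $\left(\begin{smallmatrix}j_*&c\tau_{x\bar a}\\0&1\end{smallmatrix}\right)$. So each term of the sum over $T_0$ transforms under $\Gamma^0(4)$ as $\varphi$ does.

Now regard $\sigma,y,\xi$ as independent variables, and consider the power series in $y,\xi$
\[
 \Phi=\varrho(J)\,\varphi_{T_0}\left(\sigma+\frac y{1-Ey},\frac\xi{1-Ey}\right)
 \exp\left(\tpi\,\frac{E\,T_0(\xi)}{1-Ey}\right).
\]
It is a variant of the Cohen-Kuznetsov series \cite[\S5]{Zag}. Put $j=c\sigma+d$, and substitute $(\gamma\sigma,y/j^2,\xi/j)$ for $(\sigma,y,\xi)$. By \eqref{eq:theta}, $E$ becomes $j^2E-cj$, so $1-Ey$ is multiplied by $j_*/j$. It follows that $\tau$ undergoes exactly the transformation above. It also follows that the new $J$ times the automorphy factor is $\operatorname{diag}(j,1)J$. Thus $\Phi$ is multiplied by $\varrho(\operatorname{diag}(j,1))$.

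Take a component of $\Phi$ on which $\operatorname{diag}(j,1)$ acts by $j^w$. Its coefficient of $y^e\xi^I$ transforms with weight $w+2e+|I|$ under $\Gamma^0(4)$. This coefficient is holomorphic, as $\theta_{01}$ has no zeros. It is bounded at the cusps. Indeed, the translates of $\varphi$ by $\SL_2(\Z)$ also have Fourier expansions over $T\ge0$, and the logarithmic derivatives of the theta constants are bounded.

Therefore $\varrho(\operatorname{diag}(\omega,1))\Phi$ is a power series in $u$ and $\Lambda^2$, whose coefficients are polynomials in $S_{uu}$ and $S_{u\bar a}$. Each of $\Lambda^2$ and $\exp(-\langle T_0,S_{\bar a\bar a}\rangle)$ is a fractional power of $\q$ times an element of $\overline K[[u,\q]]$. The exponents are nonnegative with bounded denominators, and the order of the second one tends to infinity with $T_0$. So the entries in question are power series over $\overline K$ in $u$ and a root of $\q$. They also lie in $K((x))[[\q]]$. Subtracting terms of lowest order successively, we see that they lie in $K[[u,\q]]$.

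Now suppose that $\alpha$ is special. In $Z=e^{-g/\hbar}\exp(\cW(\hat u)/\hbar)Z_\alpha$, give the rank one theory a common mass $m_0$ instead of $0$. In $P=\pm P_N$, replace $\nu$ by $\nu+m_0$ for $\nu\in N^0$. By Lemma~\ref{lem:WKB} we obtain deformations $\tilde Z$, $\tilde u$ and $\tilde\tau$. The series $\tilde u$ and the entries of $\varphi(\tilde\tau)$ lie in $K[m_0]((x))[[\q]]$.

Over $K(m_0)$ the weights $\nu+m_0$ belong to $\mathcal S$, and $\tilde Z$ satisfies the residue formula of a root which is not special. By Lemmas~\ref{lem:gauge} and \ref{lem:local}(1), the first part of the proof applies to $\tilde Z$, with some local coordinate $u'$. Lemma~\ref{lem:local}(2), applied to the local solution with $\hat u$ inserted, gives $\tilde u\in K(m_0)[[u',\q]]$. As $\tilde u=u'+O(\q)$, the assertion holds for $\tilde u$ and $\tilde\tau$ over $K(m_0)$. By successive subtraction, the entries lie in $K[m_0][[\tilde u,\q]]$. We conclude by setting $m_0=0$.
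\end{proof}

The following is part (3) of the Main Theorem. We use a basis of $Q$ to identify $\h$ with $\C^l$.

\begin{Theorem}
The entries of $\varrho\bigl(\partial(u_1,\dots,u_l)/\partial a\bigr)\varphi(\tau)$ lie in $\C[u_1,\dots,u_l,m][[\q]]$. If $b\ge0$, they have bounded degree in $u_i$ and $m$. If all entries of $b$ are positive, they are polynomials in $u_i$, $m$ and $\q$.
\end{Theorem}

\begin{proof}
The form \eqref{eq:tau} is $W$-equivariant and $W\subset\Sp(Q\oplus Q^*)$. So the entries are $W$-invariant, and lie in $\cO[[\q]]$. For each root, the matrix $\partial(u_1,\dots,u_l)/\partial(u,\bar a)$ is invertible over $K[[u,\q]]$, since the Jacobian of $f_1,\dots,f_l$ has a simple zero along the root. By Lemma~\ref{lem:mod} the entries lie in $\mathcal R$, and Proposition~\ref{prop:u} applies. In a basis of weight vectors for $\varrho$ the entries are homogeneous. This gives the remaining assertions.
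\end{proof}

Consider the principally polarized abelian variety with period matrix $\tau$, together with the holomorphic $1$-forms whose $A$-periods are $\partial a/\partial u_i$. The theorem says that all modular invariants of this pair are polynomial in $u$. Since $\tau$ is a Hessian, the family satisfies the cubic condition of Donagi-Markman \cite{DM} for an integrable system. For pure $\SU(r)$, these abelian varieties are the Jacobians of the curves in \cite[\S1]{NY}.

\end{document}
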